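\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\At}{\operatorname{At}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\cnt}{\operatorname{cnt}}
\newcommand{\own}{\operatorname{own}}

\title{The Cell-Probe Complexity of Vertex Cut Queries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An $f$-vertex cut oracle stores an $n$-vertex graph $G$ and decides, for a query set $F$ of at most $f$ vertices, whether $G-F$ is disconnected.
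Connectivity of two \emph{given} vertices in $G-F$ can be decided in $O(f^4)$ time with near-linear space.
In contrast, the known vertex cut oracles of comparable size spend about $2^f$ time.
The evidence that this exponential cost is necessary has been conditional, and concerns $f=\Omega(\log n)$.

We prove unconditionally that it is necessary, and determine it up to a constant factor for small $f$.
\begin{itemize}
\item \textbf{Tight Query Time:}
With $\tilde O(n)$ space, the optimal query time is $\Theta(2^f/\sqrt f)$ for all $2\le f\le\log\log n-\log\log\log n$.
The upper bound is deterministic.
The lower bound holds in the cell-probe model, for adaptive Monte Carlo oracles with unlimited preprocessing.
For each fixed $f$, an error-free oracle that makes fewer than $\binom{f}{\lfloor f/2\rfloor}$ probes needs $n^{1+\Omega_f(1)}$ space.

\item \textbf{More Faults:}
For larger, polylogarithmic $f$, we obtain a lower bound within an $O(\log\log n)$ factor of the highest static bound known for any explicit problem with as many queries.
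For $f\ge\log n$ this factor disappears.
\end{itemize}
The proof runs a batch of queries chosen inside a sparse random set of potential cuts.
This makes the exponentially many subsets of a query behave like independent look-ups.
The same theorem gives a tight $\Omega(f^2)$ bound for connectivity under a small number $f$ of vertex activations, and an exponential bound for dictionary look-up with mismatches.
\end{abstract}

\tableofcontents

\section{Introduction}

There are two basic questions to ask about a graph after some of its vertices fail.
The local question is whether two specified vertices are still connected.
The global question is whether the graph is still in one piece.
This paper is about the price of the second question.

\begin{problem}[$f$-Vertex Cut Oracle]
Store a connected undirected $n$-vertex graph $G=(V,E)$ so that, given $F\subseteq V$ with $|F|\le f$, one can decide whether $G-F$ is disconnected.
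\end{problem}

The local question is answered by \emph{vertex-failure connectivity oracles}, which have a long history~\cite{DP20,LS22,LW24}.
Li, Long, Pidugu, Saranurak and Wang~\cite{LLPSW26} recently obtained $O(f^4)$ time, independent of $n$, with near-linear space.

The global question was raised for minimum cuts by Pettie and Yin~\cite{PY21}.
Jiang, Parter and Petruschka~\cite{JPP25} gave the first general solution, with $\tilde O(n)$ space and $\tilde O(2^f)$ query time for $f=O(\log n)$.\footnote{The notation $\tilde O(\cdot)$ suppresses factors polylogarithmic in $n$. Logarithms are binary, except for $\ln$.}
Kosinas~\cite{Kos25} achieved query time $O((f^4+2^ff^2)\log n)$ by a different method, and Li et al.~\cite{LLPSW26} improved this to $O(f^4+2^ff^2)$.
Each of these oracles may end up testing every subset of $F$.

Is this search necessary?
Under the Strong Exponential Time Hypothesis, an oracle with truly subquadratic preprocessing cannot have truly sublinear query time once $f$ is a large enough multiple of $\log n$~\cite{LS22,JPP25}.
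This statement is conditional and does not identify the base of the exponential.
It also leaves open the natural regime of a few failures in a large network.
For example, it is consistent with an oracle that has $2^{O(f)}n$ space and $O(f^2)$ query time.
The unconditional lower bound of~\cite{JPP25} concerns space only.

\paragraph{Our Contribution.}
We rule out such an oracle without any assumption, and give a matching construction.

\begin{theorem}[Optimal Query Time]\label{thm:main}
Fix $c\ge1$. Let $n$ be sufficiently large and let $2\le f\le\log\log n-\log\log\log n$.
Among $f$-vertex cut oracles occupying $O(n\log^c n)$ words of $\Theta(\log n)$ bits, the optimal query time is
\[
\Theta\big(2^f/\sqrt f\,\big).
\]
The upper bound is deterministic and holds on the word RAM.
The lower bound holds for the expected number of cell probes, even with error probability $1/3$.
\end{theorem}

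Together with~\cite{LLPSW26}, this separates the global and the local question by a factor exponential in $f$.
To our knowledge, it is the first unconditional query lower bound for either question that is superlinear in $f$.
We now state the two directions in more general form.

\paragraph{The Lower Bound.}
Consider an oracle with at most $sn$ cells of $w$ bits, where $s\ge2$ and $w\ge\log n$.
Our bounds depend on these resources through
\begin{equation}\label{eq:L}
L:=\frac{\log n}{\log(swf)}.
\end{equation}
If $s,w,f$ are polylogarithmic, then $L=\Theta(\log n/\log\log n)$.
If they are $n^{o(1)}$, then $L\to\infty$.

\begin{theorem}[Exponential Lower Bound]\label{thm:sharp}
Let $f\ge2$, $D=\binom{f}{\lfloor f/2\rfloor}$ and $0<\gamma\le1$, and suppose that $L\ge120D/\gamma$.
An $f$-vertex cut oracle with error probability at most $\varepsilon$ must make at least
\[
(1-2\varepsilon-\gamma)\,D
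\]
probes in expectation, on some query in some graph with $O(fn)$ edges.
\end{theorem}

Taking $\varepsilon=0$ and $\gamma=1/(2D)$ shows that an error-free oracle with at most $D-1$ probes has $swf>n^{1/(240D^2)}$.
Thus, for fixed $f$ and logarithmic word size, going below $D$ probes requires polynomially more than linear space.
Since preprocessing is free and $s$ may be any function of $f$, no amount of tabulation depending only on $f$ helps.
The bound also applies to oracles that count the components of $G-F$, such as that of~\cite{Kos25}.

\paragraph{The Upper Bound.}
The middle binomial coefficient is the right answer, up to a constant factor.
Below, $\alpha(n)$ denotes the slowly growing function from the space bound of~\cite{LLPSW26}; we may take $\alpha(n)=\log^*n$.

\begin{theorem}[A Faster Oracle]\label{thm:upper}
For $1\le f\le\log n$, there is a deterministic $f$-vertex cut oracle with $O(f2^fn+f^2n\alpha(n))$ words of space and $O(2^f/\sqrt f)$ query time.
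\end{theorem}

In the range of Theorem~\ref{thm:main}, this space is $O(n\log n)$ and $\binom f{\lfloor f/2\rfloor}=o(L)$.
Hence Theorems~\ref{thm:sharp} and~\ref{thm:upper} imply Theorem~\ref{thm:main}.

\paragraph{More Faults.}
For larger $f$ we get the following tradeoff.

\begin{theorem}[General Tradeoff]\label{thm:general}
Let $f\ge2$ and $L\ge1440$.
An $f$-vertex cut oracle with error probability at most $1/3$ has expected query time
\[
\Omega\Big(\min\Big\{\frac{2^f}{\sqrt f},\ \frac{fL}{\log L}\Big\}\Big).
\]
If $f\ge L$, its expected query time is $\Omega(fL)$.
\end{theorem}

We do \emph{not} prove a $2^{\Omega(f)}$ bound for all $f\le\log n$, and Theorem~\ref{thm:general} is far from the upper bound at the top of that range.
The obstacle is a general one.
For explicit static problems with $m$ queries and space overhead $s$, the highest known lower bounds have the form $\Omega(\log m/\log s)$~\cite{Sie04,PTW10,Lar12}.
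Here $\log m\le f\log n$.
So when $s=\log^cn$ and $w,f$ are polylogarithmic, a bound of $\omega(fL)$ would exceed this long-standing record.

\paragraph{On Incremental Updates and Dictionaries.}
The method is not specific to cuts.
In the \emph{activation} problem, some vertices of a graph are switched off.
A query switches on at most $f$ of them and asks whether two given vertices are connected.
This is the incremental case of the sensitivity oracles in~\cite{HN16,LW24}, where quadratic dependence on $f$ is justified by conjectures such as OMv~\cite{HKNS15}.
In \emph{$k$-mismatch look-up}~\cite{CGL04}, one stores a set of strings and asks whether some stored string is within Hamming distance $k$ of the query.

\begin{theorem}\label{thm:other}
The following hold for data structures with error probability at most $1/3$.
\begin{enumerate}
\item For $f\ge2$ and $L\ge400$, an activation oracle for $n$-vertex graphs with $sn^2$ cells needs $\Omega(f\min\{f,L\})$ probes.
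For $f\le L$, this is tight.
\item Let $f=2k$ and $L\ge720\binom{2k}{k}$.
With $sn$ cells, $k$-mismatch look-up among $n$ strings of length $2k$ over an alphabet of size at most $n$ needs $\binom{2k}k/6$ probes.
\end{enumerate}
\end{theorem}

\paragraph{Related Work.}
Our lower bound builds on the idea of running many queries in parallel, due to P\u{a}tra\c{s}cu and Thorup~\cite{PT09}.
It is closest to P\u{a}tra\c{s}cu's reductions from lopsided set disjointness~\cite{Pat11}, which split a set into disjoint paths of a butterfly graph.
His bound for partial match is at most linear in the dimension.
Recording only the set of probed cells and their contents is familiar from cell sampling and from certificates~\cite{PTW10,WY14}.
The new ingredient is the way the batch is chosen: the highly dependent subsets of the queries are packed inside an independent random set.
The packing estimate itself is the alteration argument that Bollob\'as~\cite{Bol88} used for edge-disjoint cliques.
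For indexing with wildcards or mismatches, exponential bounds were known on the pointer machine and conditionally~\cite{AN16,CFS19}.

The upper bound uses a variant of the DFS reduction of~\cite{Kos25,LLPSW26}.
Its $O(2^f/\sqrt f)$ search is in the spirit of Hansel's algorithm for identifying a monotone Boolean function~\cite{Han66}.

\paragraph{Organization.}
Section~\ref{sec:prelim} fixes the model.
The oracle of Theorem~\ref{thm:upper} is in Section~\ref{sec:upper}, which is independent of the rest.
Section~\ref{sec:lower} contains the main argument and proves Theorems~\ref{thm:sharp} and~\ref{thm:general}; it opens with an overview.
Section~\ref{sec:other} proves Theorem~\ref{thm:other}.

\section{Preliminaries}\label{sec:prelim}

We write $[k]=\{1,\dots,k\}$, and call $F\subseteq V$ a \emph{cut} if $G-F$ is disconnected.

In the cell-probe model~\cite{Yao81}, the memory consists of $S$ cells of $w$ bits.
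Its contents are an arbitrary function of the input and of a random string $\omega$.
The query algorithm knows the query and $\omega$, reads cells adaptively, and computes for free.
It has \emph{error} $\varepsilon$ and \emph{query time} $t$ if, for every input and query, it errs with probability at most $\varepsilon$ and reads at most $t$ cells in expectation.
Both quantities are taken over $\omega$.

Mutual information $I(\cdot\,;\cdot)$ is measured in nats.
We need one standard estimate.

\begin{lemma}\label{lem:bias}
Let $X=(X_a)_a$ be a finite vector of independent bits, each with mean $\rho$, and let $\pi$ be any random variable.
Then
\[
\E\sum_a\big(\Pr[X_a=1\mid\pi]-\rho\big)^2\le I(X;\pi).
\]
\end{lemma}
\begin{proof}
By Pinsker's inequality, the term of $a$ has expectation at most $I(X_a;\pi)$.
By independence, $\sum_aI(X_a;\pi)\le I(X;\pi)$.
\end{proof}

\section{A Faster Vertex Cut Oracle}\label{sec:upper}

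\paragraph{Building Blocks.}
We use the following oracle for the local question.

\begin{theorem}[{\cite[Theorem 1.1]{LLPSW26}}]\label{thm:local}
There is a deterministic data structure of $O(f^2n\alpha(n))$ words that processes a set $F$ of at most $f$ vertices in $O(f^4)$ time, and then decides connectivity of any two vertices in $G-F$ in $O(f^3)$ time.
\end{theorem}

We also use two classical facts.
A static dictionary with keys of $O(1)$ words can be stored in linear space with constant worst-case look-up time~\cite{FKS84}.
The subsets of a $k$-element set can be partitioned into $\binom k{\lfloor k/2\rfloor}$ chains under inclusion~\cite{BTK51}.

\paragraph{From Cuts to Subsets.}
Let $T$ be a DFS tree of $G$, and let $T_v$ be the vertex set of the subtree rooted at $v$.
Let $B(v)$ be the set of vertices outside $T_v$ that have a neighbor in $T_v$.
These are all proper ancestors of $v$.
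Let $Y$ consist of the first $f+1$ vertices in preorder.
As $Y$ is closed under taking ancestors, $T_v\cap Y=\emptyset$ for every $v\notin Y$.
Call $v$ \emph{light} if $v\notin Y$ and $|B(v)|\le f$.

\begin{lemma}\label{lem:dfs}
Let $|F|\le f$, and let $W$ be the set of vertices outside $F$ that are in $Y$ or have a child in $F$.
Then $F$ is a cut if and only if
\begin{enumerate}
\item[(i)] two vertices of $W$ are disconnected in $G-F$, or
\item[(ii)] some light vertex $v\notin F$ has $B(v)\subseteq F$.
\end{enumerate}
\end{lemma}
\begin{proof}
Clearly (i) implies that $F$ is a cut.
Under (ii), the component of $v$ lies in $T_v$, so it avoids the nonempty set $Y-F$.

Conversely, suppose that $F$ is a cut and (i) fails.
Then some component $K$ of $G-F$ avoids $W$.
Let $v$ be a vertex of minimum depth in $K$, and note that $v\notin Y$.
If $T_v$ met $F$, the parent of a shallowest vertex in $T_v\cap F$ would lie in $K\cap W$.
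Hence $T_v\cap F=\emptyset$ and $T_v\subseteq K$.
A vertex of $B(v)-F$ would belong to $K$ and be shallower than $v$.
Thus $B(v)\subseteq F$, and (ii) holds.
\end{proof}

Since $|W|\le2f+1$, Theorem~\ref{thm:local} tests (i) in $O(f^4)$ time.
It remains to test (ii).

\paragraph{Constructing the Oracle.}
Let $\Delta$ consist of $\emptyset$ and all subsets of the sets $B(v)$ with $v$ light.
This family is closed under taking subsets and has $O(2^fn)$ members.
Give each $X\in\Delta$ an integer name $\id(X)$ of $O(\log n)$ bits, and fix an order on $V$.
In addition to $T$ and the oracle of Theorem~\ref{thm:local}, we store:
\begin{itemize}
\item the sorted set $B(v)$ for each light $v$, and the name of each singleton in $\Delta$;
\item for each $X\in\Delta$, the number $\cnt(X)$ of light vertices $v$ with $B(v)\subseteq X$;
\item a dictionary mapping $(\id(X'),\id(X''))$ to $\id(X)$, for every $X\in\Delta$ and every split of the sorted set $X$ into a prefix $X'$ and a suffix $X''$, either of which may be empty;
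\item minimum chain partitions of $2^{[k]}$ for $k\le f$, and a table giving the number of ones in each $f$-bit word.
\end{itemize}
These items take $O(f2^fn)$ words.

\paragraph{Answering Queries.}
For $X\subseteq F$, let $\own(X)$ count the light vertices $v\in F$ with $B(v)\subseteq X$.
Call $X\subseteq F$ a \emph{witness} if $X\in\Delta$ and $\cnt(X)>\own(X)$.
For $X\in\Delta$, this inequality says exactly that some light $v\notin F$ has $B(v)\subseteq X$.
So (ii) holds if and only if a witness exists.
Moreover, a subset of $F$ that belongs to $\Delta$ and contains a witness is itself a witness.

Split the sorted set $F$ into a prefix $F_1$ and a suffix $F_2$ whose sizes differ by at most one.
For each $i\in\{1,2\}$ and each $X_i\subseteq F_i$, compute two values:
\begin{itemize}
\item The name $\id(X_i)$, or the fact that $X_i\notin\Delta$.
Processing the sets by increasing size, this takes one look-up per set, by splitting off the last element.
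\item An $f$-bit mask marking the light $v\in F$ with $B(v)\subseteq F$ and $B(v)\cap F_i\subseteq X_i$.
\end{itemize}
This takes $O(f^2+f2^{f/2})$ time.
Afterwards, any set $X=X_1\cup X_2$ can be tested in constant time.
One look-up decides whether $X\in\Delta$ and locates $\cnt(X)$, and $\own(X)$ is the number of ones common to the two masks.

Now take the chain partitions of $2^{F_1}$ and $2^{F_2}$.
For each pair of chains $P_1\subset\dots\subset P_a$ and $Q_1\subset\dots\subset Q_b$, one from each partition, perform the following walk.
Start at $(i,j)=(1,b)$.
If $P_i\cup Q_j\in\Delta$, test whether it is a witness and increase $i$.
Otherwise, decrease $j$.
Stop when $i>a$ or $j<1$.
We report that (ii) holds if some walk finds a witness.

\paragraph{Correctness and Query Time.}
Suppose that $P_{i^*}\cup Q_{j^*}$ is a witness.
Then $P_i\cup Q_{j^*}\in\Delta$ for all $i\le i^*$, so the walk cannot move below $j^*$ while $i\le i^*$.
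It therefore leaves row $i^*$ at a member $P_{i^*}\cup Q_j$ of $\Delta$ with $j\ge j^*$, and this member is a witness.

A walk takes at most $a+b$ steps.
Writing $f_i=|F_i|$, the total number of steps is at most
\[
2^{f_1}\binom{f_2}{\lfloor f_2/2\rfloor}+2^{f_2}\binom{f_1}{\lfloor f_1/2\rfloor}=O(2^f/\sqrt f).
\]
The remaining $O(f^4+f2^{f/2})$ time is also $O(2^f/\sqrt f)$.
This proves Theorem~\ref{thm:upper}.

\section{Lower Bounds for Vertex Cut Oracles}\label{sec:lower}

\subsection{Technical Overview}

\paragraph{Pattern Problems.}
We work with a graph-free problem in which a query has $f$ coordinates, and the answer is the OR of one stored bit for each of many subsets of these coordinates.

\begin{definition}[Pattern]
Let $1\le r\le f$ and $\mu\ge0$.
An \emph{$(f,r,\mu)$-pattern} is a nonempty family $\cS$ of $r$-element subsets of $[f]$ with the following property.
If $J\subseteq[f]$ contains a member of $\cS$, then it contains at most $1+\mu(|J|-r)$ members.
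\end{definition}

\begin{definition}[Pattern Problem]
Fix a pattern $\cS$ of size $D$ and a positive integer $N$.
An \emph{atom} is a pair $(I,x)$ with $I\in\cS$ and $x\in[N]^I$.
Let $\cA$ be the set of all atoms, and let $M=|\cA|=DN^r$.
A \emph{query} is a vector $q\in[N]^f$, and its $D$ atoms are
\[
\At(q)=\{(I,q|_I):I\in\cS\}.
\]
The problem $\mathsf{Pat}(\cS,N)$ is to store a set $H\subseteq\cA$ and decide, given $q$, whether $\At(q)\cap H\ne\emptyset$.
\end{definition}

A bit vector solves this problem with $D$ probes.
Our main technical theorem says that this is optimal unless the space is substantially larger than $M$.

\begin{theorem}[Pattern Lower Bound]\label{thm:pattern}
Let $\cS$ be an $(f,r,\mu)$-pattern of size $D$, and let $0<\gamma\le1$.
Suppose that a data structure for $\mathsf{Pat}(\cS,N)$ has $S$ cells of $w$ bits, error $\varepsilon$ and query time $t$.
If some number $R$ satisfies
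\[
R\ge\max\{D,\ w,\ S/M,\ 10/\gamma\}
\qquad\text{and}\qquad
N\ge2f\,R^{30\mu/\gamma},
\]
then $t\ge(1-2\varepsilon-\gamma)D$.
\end{theorem}

\paragraph{Why the Usual Argument Stops Early.}
Cell sampling would retain a small fraction of the memory and argue that the queries it still resolves reveal too much about $H$.
The trouble is that the atoms of a query are highly dependent.
If every coordinate is restricted to a $\delta$-fraction of its values, then a $\delta^f$-fraction of the queries survives, but only a $\delta^r$-fraction of the atoms.
So counting the resolved queries exposes just $f/r$ degrees of freedom, however large $D$ is.

\paragraph{Sampling the Atoms First.}
We reverse the order of the choices.
First, sample a set $A$ containing each atom independently with a small probability $p$.
Then choose a batch of atom-disjoint queries, \emph{all} of whose atoms lie in $A$.
A given query is available only with probability $p^D$.
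But there are $N^f$ queries, and when $N\ge2fp^{-\mu}$ we can find a batch of about $pM$ of them, up to a factor polynomial in $D$.

The benefit is that no fixed small set of atoms can meet $A$ often, regardless of its structure.
Roughly, pointing to one atom of $A$ costs $\log(1/p)$ bits.
On the other hand, the batch is so large that naming the \emph{set} of cells it probes costs only about $\log(1/p)$ bits per cell.
Thus each probe can point to about one atom.

If $t$ is noticeably less than $D$, many atoms of the batch remain hidden among a much larger number of candidates.
The contents of the probed cells are too short to say much about all these candidates.
The data structure then answers ``no'' while knowing almost nothing about many of the relevant bits, and so it errs too often.

\paragraph{Roadmap.}
Section~\ref{sec:packing} constructs the batch.
Section~\ref{sec:proof} proves Theorem~\ref{thm:pattern}.
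Section~\ref{sec:reduction} encodes pattern problems as graphs and chooses the patterns.

\subsection{Packing Queries in a Random Set}\label{sec:packing}

\begin{lemma}[Packing]\label{lem:packing}
Let $0<p\le1$ and $N\ge2fp^{-\mu}$.
Let $A$ contain each atom independently with probability $p$.
There is a randomized rule that selects, given $A$, a set $\cP$ of queries such that the sets $\At(q)$ for $q\in\cP$ are pairwise disjoint subsets of $A$, and
\[
\E|\cP|\ge\frac{pM}{8D^2}.
\]
\end{lemma}
\begin{proof}
Call $q$ \emph{available} if $\At(q)\subseteq A$.
The expected number of available queries is $\nu=N^fp^D$.
Let $\Gamma$ be the expected number of ordered pairs $(q,q')$ of available queries that share an atom.
We include the pairs with $q=q'$, so $\Gamma\ge\nu$.

For $J\subseteq[f]$, let $e(J)$ be the number of members of $\cS$ contained in $J$.
At most $N^{2f-|J|}$ pairs of queries agree in exactly the positions $J$.
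Each such pair shares $e(J)$ atoms, and both its queries are available with probability $p^{2D-e(J)}$.
A set $J$ with $e(J)\ge1$ is obtained from a member of $\cS$ by adding some number $j$ of positions, and then $e(J)\le1+\mu j$.
Hence
\begin{align*}
\frac{\Gamma}{\nu^2}
&\le\sum_{J:\,e(J)\ge1}N^{-|J|}p^{-e(J)}
\le\frac{D}{pN^r}\sum_{j\ge0}\binom{f-r}{j}\Big(\frac{p^{-\mu}}N\Big)^j\\
&\le\frac D{pN^r}\Big(1+\frac1{2f}\Big)^f
\le\frac{2D^2}{pM}.
\end{align*}

Mark each available query independently with probability $\xi=\nu/(2\Gamma)\le1/2$.
Let $\cP$ consist of the marked queries that share no atom with another marked query.
The number of marked queries excluded from $\cP$ is at most the number of ordered pairs of distinct marked queries sharing an atom.
Therefore
\[
\E|\cP|\ge\xi\nu-\xi^2\Gamma=\frac{\nu^2}{4\Gamma}\ge\frac{pM}{8D^2}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:pattern}}\label{sec:proof}

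We may assume that $t\le D$.
Set
\[
k=\frac{30}\gamma,\qquad p=R^{-k},\qquad \theta=R^{-7},\qquad \rho=\frac1{RD}.
\]
The hypothesis on $N$ is then exactly that of Lemma~\ref{lem:packing}.

\paragraph{The Experiment.}
Make three mutually independent choices:
\begin{itemize}
\item the random string $\omega$ of the data structure;
\item an input $H$ containing each atom independently with probability $\rho$;
\item the pair $(A,\cP)$ given by Lemma~\ref{lem:packing}.
\end{itemize}
Write $\At(\cP)=\bigcup_{q\in\cP}\At(q)$ and $\kappa=\E|\cP|$.
Since $R\ge D$ and $R\ge10$,
\begin{equation}\label{eq:kappa}
\kappa\ge pM/R^3,\qquad \E|\At(\cP)|=D\kappa.
\end{equation}

Build the data structure for $H$ and run all queries in $\cP$.
Let $C$ be the set of cells they probe.
As $\cP$ is independent of $(H,\omega)$, we have $\E|C|\le t\kappa$.
Define the \emph{record}
\[
\pi=(\omega,\ C,\ \text{the contents of the cells in }C).
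\]
The answers to the queries in $\cP$ are determined by $\cP$ and $\pi$.

\begin{claim}\label{clm:record}
Conditioned on $\pi$, the variables $H$ and $\cP$ are independent.
Moreover, $I(H;\pi)\le wt\kappa$.
\end{claim}
\begin{proof}
Fix $\omega$, a set of cells $C_0$, and contents $z$ for these cells.
The record equals $(\omega,C_0,z)$ exactly when two events occur.
The first is that the memory built for $H$ agrees with $z$ on $C_0$.
The second is that the queries of $\cP$, when simulated on $z$, stay inside $C_0$ and together probe all of it.
The first event depends only on $H$ and the second only on $\cP$.
This proves conditional independence.

Since $H$ is independent of $(\cP,\omega)$,
\[
I(H;\pi)\le I(H;\pi,\cP)=I(H;\pi\mid\cP,\omega).
\]
Given $\cP$ and $\omega$, run the queries in a fixed order and list the contents of each cell when it is first probed.
This is a prefix-free encoding of $\pi$ with $w|C|$ bits.
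So the conditional entropy of $\pi$ is at most $w\,\E|C|\le wt\kappa$.
\end{proof}

\paragraph{Exposed Atoms.}
For each atom $a$, let
\[
m_\pi(a)=\Pr[a\in\At(\cP)\mid\pi],
\]
and let $Z_\pi=\{a:m_\pi(a)\ge\theta\}$.
We call the atoms in $Z_\pi$ \emph{exposed}.
By~\eqref{eq:kappa},
\begin{equation}\label{eq:mass}
\E\sum_am_\pi(a)=D\kappa,\qquad\E|Z_\pi|\le D\kappa/\theta.
\end{equation}
The next claim makes precise that a probe exposes about one atom of the batch.
It is the only place where we use the independence of the atoms in $A$.

\begin{claim}\label{clm:exposed}
$\E|A\cap Z_\pi|\le(t+0.6\gamma D)\,\kappa$.
\end{claim}
\begin{proof}
Let $\lambda=(k-8)\ln R$ and $\beta=R^{-(k+4)}$.
For every fixed set $Z$ of atoms,
\begin{equation}\label{eq:mgf}
\E\exp\big(\lambda|A\cap Z|-pe^\lambda|Z|\big)
=(1-p+pe^\lambda)^{|Z|}\,e^{-pe^\lambda|Z|}\le1.
\end{equation}

Condition on $H$ and $\omega$.
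This leaves the distribution of $A$ unchanged and fixes the memory.
The record is now a function of $C$, so each possible value $C_0$ of $C$ determines a fixed set $Z(C_0)$ of exposed atoms.
Bounding the term of the actual value $C$ by the sum over all possible values, and applying~\eqref{eq:mgf} to each, gives
\[
\E\Big[\beta^{|C|}\exp\big(\lambda|A\cap Z_\pi|-pe^\lambda|Z_\pi|\big)\ \Big|\ H,\omega\Big]
\le\sum_{C_0\subseteq[S]}\beta^{|C_0|}\le e^{\beta S}.
\]
Average over $H$ and $\omega$, and apply Jensen's inequality:
\begin{equation}\label{eq:jensen}
\lambda\,\E|A\cap Z_\pi|\le\ln(1/\beta)\,\E|C|+pe^\lambda\,\E|Z_\pi|+\beta S.
\end{equation}

The first term on the right is at most $(k+4)t\kappa\ln R$.
Since $pe^\lambda=\theta/R$, the second is at most $D\kappa/R\le\kappa$ by~\eqref{eq:mass}.
Since $S\le RM$, the third is at most $pM/R^3\le\kappa$ by~\eqref{eq:kappa}.
Using $\ln R>2$ and $t\le D$, we obtain
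\[
\frac{\E|A\cap Z_\pi|}\kappa
\le\frac{(k+4)t+1}{k-8}
\le t+\frac{13D}{k-8}
\le t+0.6\gamma D,
\]
where the last step uses $k-8\ge22/\gamma$.
\end{proof}

Next, we show that the record says little about the input bits of the unexposed atoms that the batch is likely to use.
Put $b_\pi(a)=\Pr[a\in H\mid\pi]$.

\begin{claim}\label{clm:hidden}
$\displaystyle\E\sum_{a\notin Z_\pi}m_\pi(a)\,|b_\pi(a)-\rho|\le\kappa/R^2$.
\end{claim}
\begin{proof}
An unexposed atom has $m_\pi(a)^2\le\theta\,m_\pi(a)$.
Hence $\E\sum_{a\notin Z_\pi}m_\pi(a)^2\le\theta D\kappa$ by~\eqref{eq:mass}.
Lemma~\ref{lem:bias} and Claim~\ref{clm:record} give $\E\sum_a(b_\pi(a)-\rho)^2\le wt\kappa$.
By Cauchy--Schwarz, the quantity in the claim is at most $\kappa\sqrt{\theta Dwt}$.
This is at most $\kappa/R^2$, because $D,w,t\le R$ and $\theta=R^{-7}$.
\end{proof}

\paragraph{Counting Missed Atoms.}
Let $\cP_{\rm no}\subseteq\cP$ be the set of queries on which the data structure reports that $\At(q)\cap H=\emptyset$.
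We estimate in two ways the expected number of atoms of $H$ that these queries miss:
\[
\Phi=\E\sum_{q\in\cP_{\rm no}}|\At(q)\cap H|.
\]

For fixed $q$ and $H$ with $\At(q)\cap H\ne\emptyset$, the answer is ``no'' with probability at most $\varepsilon$.
Also, $\E|\At(q)\cap H|=\rho D=1/R$ for each fixed $q$.
Since $\cP$ is independent of $(H,\omega)$,
\begin{equation}\label{eq:upperPhi}
\Phi\le\varepsilon\kappa/R.
\end{equation}
Similarly, a fixed query has no atom in $H$ with probability at least $1-1/R$, so
\begin{equation}\label{eq:no}
\E|\cP_{\rm no}|\ge(1-\varepsilon)(1-1/R)\,\kappa.
\end{equation}

For the other estimate, define
\[
u_\pi(a)=\Pr\big[a\in\At(q)\text{ for some }q\in\cP_{\rm no}\ \big|\ \pi\big]\le m_\pi(a).
\]
Given $\pi$, the set $\cP_{\rm no}$ is a function of $\cP$, and so it is independent of $H$ by Claim~\ref{clm:record}.
As the queries in $\cP$ are atom-disjoint,
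\[
\Phi=\E\sum_au_\pi(a)\,b_\pi(a)
\qquad\text{and}\qquad
\E\sum_au_\pi(a)=D\,\E|\cP_{\rm no}|.
\]
The exposed atoms contribute to the second sum at most
\[
\E\sum_{a\in Z_\pi}m_\pi(a)=\E|\At(\cP)\cap Z_\pi|\le\E|A\cap Z_\pi|.
\]
Dropping them from the first sum and applying Claim~\ref{clm:hidden}, we get
\[
\Phi\ge\rho\,\E\sum_{a\notin Z_\pi}u_\pi(a)-\frac\kappa{R^2}
\ge\rho\big(D\,\E|\cP_{\rm no}|-\E|A\cap Z_\pi|\big)-\frac\kappa{R^2}.
\]
Substitute~\eqref{eq:upperPhi},~\eqref{eq:no} and Claim~\ref{clm:exposed}, and multiply by $R/\kappa$.
This yields
\[
\varepsilon\ge(1-\varepsilon)\Big(1-\frac1R\Big)-\frac tD-0.6\gamma-\frac1R.
\]
Since $2/R\le0.2\gamma$, it follows that $t/D\ge1-2\varepsilon-\gamma$.
This proves Theorem~\ref{thm:pattern}.

\subsection{From Patterns to Vertex Cuts}\label{sec:reduction}

\begin{lemma}[Reduction]\label{lem:reduction}
Let $f\ge2$ and $0<\gamma\le1$.
Let $\cS$ be an $(f,r,\mu)$-pattern of size $D$, and suppose that
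\[
L\ge60\,r(\mu+1)/\gamma.
\]
Then an $f$-vertex cut oracle with $sn$ cells of $w$ bits and error $\varepsilon$ has query time at least $(1-2\varepsilon-\gamma)D$.
This holds even if the input is promised to be $r$-connected and to have $O(fn)$ edges.
\end{lemma}
\begin{proof}
Let $N_0=(n/(4fD))^{1/r}$, $N=\lfloor N_0\rfloor$ and $R=(swf)^2$.
We first check the hypotheses of Theorem~\ref{thm:pattern}, and then construct the graphs.

\emph{Parameters.}
Put $\Lambda=\log(swf)$, so that $\log n=L\Lambda$.
Note that $60\le L\le\log n\le w$.
The definition of a pattern, applied to $J=[f]$, gives
\[
D\le f(\mu+1)\le fL\le fw.
\]
Thus $\log(4fD)\le2\Lambda$, and
\[
\log N_0\ge\frac{L-2}r\,\Lambda\ge\Big(1+\frac{60\mu}\gamma\Big)\Lambda.
\]
As $\Lambda\ge\log(4f)$, this gives $N_0\ge4fR^{30\mu/\gamma}$, and hence $N\ge2fR^{30\mu/\gamma}$.

Since $N_0\ge2r$, we also have $N^r\ge N_0^r(1-1/N_0)^r\ge N_0^r/2$.
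Therefore
\[
\frac n{8f}\le M\le\frac n{4f}.
\]
In particular, $sn/M\le8fs\le R$.
Finally, $D\le R$, $w\le R$ and $10/\gamma\le L\le R$.

\emph{The graph.}
For $H\subseteq\cA$, define $G_H$ as follows.
\begin{itemize}
\item Start with a clique $K$ on $f+1$ vertices, and fix one vertex $z\in K$.
\item For each $i\in[f]$ and $y\in[N]$, add a vertex $u_{i,y}$ adjacent to all of $K$.
\item For each atom $a=(I,x)$, add a vertex $v_a$ adjacent to the $r$ vertices $u_{i,x_i}$ with $i\in I$.
If $a\notin H$, also join $v_a$ to $z$.
\end{itemize}
There are $f+1+fN+M\le n$ vertices so far, since $fN\le n/4$, $M\le n/4$ and $f\le n^{1/60}$.
Pad the graph to $n$ vertices with new vertices adjacent to all of $K$.
It has $O(fn)$ edges.
It is $r$-connected: after deleting fewer than $r$ vertices, some vertex of $K$ survives and every surviving $v_a$ retains a neighbor $u_{i,y}$.

For a query $q$, let $F_q=\{u_{i,q_i}:i\in[f]\}$.
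In $G_H-F_q$, every vertex other than the $v_a$ is in the component of $K$.
A vertex $v_a$ is outside that component exactly when $a\in H$ and all its $r$ neighbors are deleted, that is, when $a\in H\cap\At(q)$.
So $F_q$ is a cut if and only if $\At(q)\cap H\ne\emptyset$.
The oracle therefore solves $\mathsf{Pat}(\cS,N)$, and Theorem~\ref{thm:pattern} applies.
\end{proof}

It remains to choose the patterns.

\begin{lemma}\label{lem:patterns}
The following families are patterns.
\begin{enumerate}
\item For $1\le r<f$, all $r$-element subsets of $[f]$, with $\mu=(\binom fr-1)/(f-r)$.
\item For $1\le r\le f/2$, all $r$-element subsets of each of $\lfloor f/(2r)\rfloor$ disjoint blocks of size $2r$, with $\mu=\binom{2r}r/r$.
\item For $1\le b\le f/2$, the edges of $\lfloor f/(2b)\rfloor$ vertex-disjoint copies of $K_{b,b}$ on $[f]$, with $r=2$ and $\mu=b$.
\end{enumerate}
\end{lemma}
\begin{proof}
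The sequence $j\mapsto\binom jr$ is convex for $j\ge r$.
It therefore lies below the chord joining $j=r$ and $j=f$, which proves item~1.

In item~2, the same argument shows that $j\ge r$ positions in a single block contain at most $1+\mu(j-r)$ members.
In item~3, a set with $x\ge1$ left and $y\ge1$ right vertices in one copy contains $xy=1+(x-1)y+(y-1)\le1+b(x+y-2)$ edges.
So in both items the required bound holds within each block.
Also $\mu r\ge1$, so any $j$ positions in a block contain at most $\mu j$ members.
Now let $J$ contain a member of the family.
Use the first bound for the block of that member, use the second bound for all other blocks, and add them up.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Use item~1 of Lemma~\ref{lem:patterns} with $r=\lfloor f/2\rfloor$.
Since $r\le f-r$ and $r\le D$, we have $r(\mu+1)\le D-1+r\le2D$.
Thus $L\ge120D/\gamma$ suffices for Lemma~\ref{lem:reduction}.
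\end{proof}

Other values of $r$ show that high connectivity does not remove the search over subsets.
For fixed $1\le r<f$ and $s,w=n^{o(1)}$, an error-free oracle needs $(1-o(1))\binom fr$ probes even on $r$-connected graphs.
Binomial terms of this kind appear in the upper bound of Kosinas~\cite{Kos25} for such graphs.

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Take $\gamma=1/6$, so that Lemma~\ref{lem:reduction} gives $t\ge D/6$ whenever $L\ge360\,r(\mu+1)$.

Let $r$ be the largest integer with $1\le r\le f/2$ and $\binom{2r}r\le L/720$.
It exists because $L\ge1440$.
The pattern in item~2 of Lemma~\ref{lem:patterns} has $r(\mu+1)\le2\binom{2r}r\le L/360$, and its size is
\[
D=\Big\lfloor\frac f{2r}\Big\rfloor\binom{2r}r\ge\frac f{4r}\binom{2r}r.
\]
If $r=\lfloor f/2\rfloor$, then $D=\Omega(2^f/\sqrt f)$.
Otherwise, maximality gives $\binom{2r}r\ge\frac14\binom{2r+2}{r+1}=\Omega(L)$.
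Since $2^r\le\binom{2r}r\le L$, we get $D=\Omega(fL/\log L)$.

For $f\ge L$, use item~3 with $b=\lfloor L/1440\rfloor$.
Here $r(\mu+1)=2(b+1)\le4b\le L/360$, and $D\ge fb/4=\Omega(fL)$.
\end{proof}

\section{Lower Bounds for Activations and Dictionaries}\label{sec:other}

We now prove the two parts of Theorem~\ref{thm:other}.
In both, we take $\varepsilon=1/3$ and $\gamma=1/6$.

\paragraph{Vertex Activations.}
We count the probes of the activation and of the connectivity query together.
Use item~3 of Lemma~\ref{lem:patterns} with $b=\min\{\lfloor f/2\rfloor,\lfloor L/400\rfloor\}$, and let $N=\lfloor(n-2)/f\rfloor\ge n/(2f)$.

The graph has two active vertices $x,y$, and a switched-off vertex $u_{i,j}$ for each $i\in[f]$ and $j\in[N]$.
Join $u_{i,j}$ to $x$ if $i$ is a left vertex of the pattern, and to $y$ if $i$ is a right vertex.
An atom specifies one left and one right vertex $u_{i,j}$; join these two when the atom belongs to $H$.
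Pad with isolated switched-off vertices.
Activating $\{u_{i,q_i}:i\in[f]\}$ connects $x$ to $y$ exactly when $\At(q)\cap H\ne\emptyset$.

Let $R=(swf)^2$ and $\Lambda=\log(swf)$.
Then $D\le fb\le R$ and $sn^2/M\le4f^2s\le R$, and also $w\le R$ and $60\le R$.
Since $360b\le0.9L\le L-2$,
\[
\log N\ge(L-1)\Lambda\ge(1+360b)\Lambda\ge\log\big(2fR^{180b}\big).
\]
Theorem~\ref{thm:pattern} gives $t\ge D/6\ge fb/24=\Omega(f\min\{f,L\})$.

For the matching upper bound, store one bit for each pair of vertices, indicating whether they are joined by a path whose internal vertices are all initially active.
This takes $n^2$ bits.
A query reads the $O(f^2)$ bits for pairs among the activated vertices and the two terminals, and tests connectivity in the resulting graph.

\paragraph{Dictionaries with Mismatches.}
Let $\cS$ consist of all $k$-element subsets of $[2k]$, and choose $N$ as in the proof of Lemma~\ref{lem:reduction}.
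For each atom $(I,x)\in H$, store the string of length $2k$ that agrees with $x$ on $I$ and has a new symbol $*$ elsewhere.
There are at most $M\le n$ strings.
If exactly $n$ are required, pad with strings over fresh symbols.

A query $q\in[N]^{2k}$ disagrees with the string of $(I,x)$ in all $k$ positions outside $I$.
So it is within distance $k$ of that string exactly when $q|_I=x$.
The dictionary thus solves $\mathsf{Pat}(\cS,N)$.
The parameter checks in Lemma~\ref{lem:reduction} and Theorem~\ref{thm:sharp} apply unchanged, and give $t\ge\binom{2k}k/6$.
Reading $*$ as a wildcard gives the same bound for a dictionary of patterns with $k$ wildcards each.

\end{document}
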